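\documentclass[11pt]{amsart}
\usepackage{fullpage, amsfonts, amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\def\h{{\mathcal H}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\del{{\partial}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\per}{per}

\begin{document}

\title{Hyperbolic volume and the size of a Heegaard Floer complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Given a Heegaard diagram of any genus for an irreducible $3$-manifold $Y$, we show that the associated Heegaard Floer chain complex has at least $\exp(\vol(Y)/26\pi)$ generators. The same holds for links. Among hyperbolic manifolds with injectivity radius bounded below, it follows that the volume and the logarithm of the size of the smallest complex agree up to a bounded factor. The proof compares a Fuglede--Kadison determinant with a permanent.
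\end{abstract}

\section{Introduction.}\label{S intro}

Given a Heegaard diagram $\h=(\Sigma,\alpha,\beta)$ for a closed, oriented $3$-manifold $Y$, let $N(\h)$ denote the number of points in $\T_\alpha\cap\T_\beta$. These points generate the chain complex $\widehat{CF}(\h)$. The least value of $N(\h)$ over all diagrams for $Y$ is the \emph{simultaneous trajectory number} $M(Y)$ of Ozsv\'ath and Szab\'o \cite{OSprop}. For a rational homology sphere it satisfies
$$|H_1(Y)|\le \rk\widehat{HF}(Y)\le M(Y).$$

Small complexes are valuable, since the differential is hard to determine. The best known ones are the \emph{spanning tree models}. Starting from a knot diagram, Ozsv\'ath and Szab\'o built a Heegaard diagram for the knot whose generators are the Kauffman states \cite{OSalt}. Greene built one with the same generators for the branched double-cover $\Sigma(K)$ \cite{Greene}. For an alternating diagram both differentials vanish, so these models are as small as possible. Greene contrasted them with the computable complexes then available, which are usually far larger than their homology. This raises a basic question: how small can a Heegaard Floer complex be, and what feature of the manifold decides the answer?

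The main result of this paper is that hyperbolic volume forces every complex to be exponentially large. Write $\vol(Y)$ for the total volume of the hyperbolic pieces in the geometric decomposition of $Y$. We prove that
\begin{equation}\label{e main}
\vol(Y)\le 26\pi\log N(\h)
\end{equation}
for every irreducible $Y$ and \emph{every} Heegaard diagram $\h$ of $Y$. The same holds for every Heegaard diagram of a link (Theorem \ref{t main}). The constant does not depend on the genus of $\h$.

Inequality (\ref{e main}) is sharp up to its constant. Combined with a standard upper bound, it gives
$$\log M(Y)\asymp \vol(Y)$$
for closed hyperbolic manifolds with injectivity radius bounded below (Theorem \ref{t converse}). It also shows that the spanning tree models are optimal, up to a fixed power, whenever the volume is proportional to the number of crossings. When the differential vanishes, it bounds the volume by the Floer homology itself. For example, an irreducible strong L-space satisfies $\vol(Y)\le26\pi\log|H_1(Y)|$. The method also bounds the Floer homology of all finite covers of $Y$ in terms of the single number $N(\h)$ (Theorem \ref{t covers}).

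We should say what is not proved. Inequality (\ref{e main}) concerns chain complexes, and in general it gives no lower bound on their homology. It does not bear on the $\delta$-grading conjectured in \cite{Greene}. For alternating knots it falls short, by a factor of $13$, of the constant $2\pi$ predicted by the Vol-Det conjecture of \cite{CKP}.
\\

The paper proceeds as follows. In $\S$\ref{S prelim} we interpret generators as perfect matchings of a bipartite graph, and we recall what we need about determinants and permanents. In $\S$\ref{S volume} we express the volume as the Fuglede--Kadison determinant of a matrix read off from $\h$. The heart of the paper is $\S$\ref{S estimate}, where we bound such a determinant by a fixed power of the number of perfect matchings (Theorem \ref{t estimate}). In $\S$\ref{S size} we deduce the results above, and in $\S$\ref{S speculation} we discuss what more might be true.
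\\

The closest earlier work concerns alternating links, for which the number of Kauffman states is the determinant. Dunfield observed experimentally that $\log\det(K)$ tracks the volume \cite{Dunfield}. Stoimenow bounded the volume by a constant multiple of $\log\det(K)$ \cite{Stoimenow}, with a better constant than ours in this case. His argument passes through the twist number of the alternating diagram, which has no counterpart for a general Heegaard diagram. Other upper bounds on volume are due to Cooper, by the length of a presentation \cite{Cooper}, and to Kojima and McShane, by the normalized entropy of a monodromy \cite{KM}. In the opposite direction, Liu bounded entropy by volume, by counting Heegaard Floer generators in covers \cite{Liu}. The estimates in $\S\S$\ref{ss converse}--\ref{ss covers} are close in spirit to his.

The idea of reading the volume from a presentation matrix is due to L\"uck, and it rests on a theorem of L\"uck and Schick \cite{Luck,LS}. Dasbach and Lal\'in studied how such determinants vary with the group, motivated by the comparison between $\det(K)$ and volume \cite{DL}. Our lower bound on permanents is that of Schrijver and Gurvits \cite{Schrijver,GS}. To our knowledge, Theorem \ref{t estimate} and inequality (\ref{e main}) are new.

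\section{Preliminaries on diagrams and determinants.}\label{S prelim}

All logarithms are natural, and Floer homology is taken with $\Z/2$ coefficients.

\subsection{Diagrams, graphs, and matchings.}\label{ss graphs}

Let $G$ be a finite bipartite graph with vertex classes $\{r_1,\dots,r_n\}$ and $\{c_1,\dots,c_n\}$. Parallel edges are allowed. Write $P(G)$ for the number of perfect matchings of $G$. Thus $P(G)=\per(m_{ij})$, where $m_{ij}$ counts the edges between $r_i$ and $c_j$.

A Heegaard diagram $\h$ determines such a graph $G(\h)$. It has a vertex $r_j$ for each curve $\beta_j$, a vertex $c_i$ for each curve $\alpha_i$, and an edge for each intersection point. A generator of $\widehat{CF}(\h)$ is the same thing as a perfect matching, so
$$N(\h)=P(G(\h)).$$
We use the same notation for a multi-pointed Heegaard diagram of a link \cite{OSlink}.

Let $\Gamma$ be a group. Label each edge $e$ of $G$ by an element $u_e\in\pm\Gamma$, and let $A_{ij}\in\Z\Gamma$ be the sum of the labels on the edges between $r_i$ and $c_j$. We say that the resulting matrix $A$ is \emph{carried by $G$}.

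\subsection{The Fuglede--Kadison determinant.}\label{ss FK}

An $n\times n$ matrix $B$ over $\C\Gamma$ acts on $\ell^2(\Gamma)^n$. Let $\Tr$ denote the von Neumann trace, normalized so that $\Tr(I)=n$, and let $\mu$ be the spectral measure of $(B^*B)^{1/2}$ with respect to it. The \emph{Fuglede--Kadison determinant} \cite{FK} is
$$\Delta(B)=\exp\int_{[0,\infty)}\log t\;d\mu(t)\in[0,\infty).$$
It vanishes if $B$ has a kernel. On injective operators it agrees with the determinant of \cite[\S3.2]{Luck}. For $b\in\C\Gamma$, write $\|b\|_1$ for the sum of the absolute values of its coefficients. This norm is submultiplicative.

We use four properties of $\Delta$.

\begin{enumerate}
\item[(D1)] $\Delta(BB')=\Delta(B)\Delta(B')$, and $\Delta(B\oplus B')=\Delta(B)\Delta(B')$.
\item[(D2)] $\Delta(zg)=|z|$ for $z\in\C$ and $g\in\Gamma$. Permutation matrices and unipotent triangular matrices have determinant $1$. If $g$ has infinite order, then $\Delta(g-1)=1$.
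\item[(D3)] $\Delta(B)\le\prod_i\sum_j\|B_{ij}\|_1$.
\item[(D4)] The function $z\mapsto\log\Delta(B_0+zB_1)$ is subharmonic on $\C$, or identically $-\infty$.
\end{enumerate}

The first two are standard. For (D3), we may assume that no row vanishes, and rescale the rows so that each inner sum equals $1$. Then $\Tr(B^*B)\le n$, and Jensen's inequality gives $\Delta(B)^{2/n}\le\Tr(B^*B)/n\le1$. Property (D4) is due to Brown \cite{Brown}. To see it, put $B=B_0+zB_1$ and $w_\epsilon=\Tr\log(\epsilon+B^*B)$. Then
$$\del_{\bar z}\del_z w_\epsilon=\epsilon\,\Tr\big[(\epsilon+B^*B)^{-1}B_1^*(\epsilon+BB^*)^{-1}B_1\big]\ge0,$$
and $w_\epsilon$ decreases to $2\log\Delta(B)$ as $\epsilon\to0$.

\subsection{$L^2$-torsion.}\label{ss torsion}

A finite, based, free chain complex $C$ over $\Z\Gamma$ is \emph{det-$L^2$-acyclic} if its $L^2$-Betti numbers vanish and it is of determinant class. It then has an $L^2$-torsion $\rho(C)\in\R$. We need two formal facts \cite[\S3.3]{Luck}.

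\begin{enumerate}
\item[(T1)] A two-term complex in degrees $k$ and $k-1$, given by a square matrix $B$, is det-$L^2$-acyclic if and only if $\Delta(B)>0$. In this case $\rho=(-1)^{k+1}\log\Delta(B)$.
\item[(T2)] Suppose $C'\subset C$ is a subcomplex spanned by part of the basis. If two of $C'$, $C$, $C/C'$ are det-$L^2$-acyclic, then so is the third, and $\rho(C)=\rho(C')+\rho(C/C')$.
\end{enumerate}

The geometric input is the following theorem, stated with geometrization taken into account.

\begin{thm}[L\"uck--Schick \cite{LS}; {\cite[Theorem 4.3]{Luck}}]\label{t LS}
Let $X$ be a compact, connected, oriented, irreducible $3$-manifold with infinite fundamental group, whose boundary is empty or a union of incompressible tori. The cellular chain complex of its universal cover is det-$L^2$-acyclic, and its $L^2$-torsion equals $-\vol(X)/6\pi$.
\end{thm}

Since $L^2$-torsion is invariant under simple homotopy equivalence, we may compute it from any handle decomposition.

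\subsection{Permanents.}\label{ss permanents}

Define $\phi(u)=(1-u)\log(1-u)$ for $0\le u\le1$, with the convention $0\log0=0$.

\begin{thm}[Schrijver \cite{Schrijver}, Gurvits; see \cite{GS}]\label{t Gurvits}
Let $(m_{ij})$ be a non-negative square matrix, and let $(p_{ij})$ be a doubly stochastic matrix that vanishes wherever $m_{ij}$ does. Then
$$\log\per(m_{ij})\ge\sum_{i,j}\Big(p_{ij}\log\frac{m_{ij}}{p_{ij}}+\phi(p_{ij})\Big).$$
\end{thm}

A \emph{fractional matching} of $G$ assigns weights $p_e\ge0$ to the edges, with total weight $1$ at each vertex. Every fractional matching satisfies
\begin{equation}\label{e Bethe}
\log P(G)\ge\sum_e\big(-p_e\log p_e+\phi(p_e)\big).
\end{equation}
Indeed, let $p_{ij}$ be the total weight of the $m_{ij}$ edges between $r_i$ and $c_j$. Summing over these edges, Jensen's inequality gives $-\sum p_e\log p_e\le p_{ij}\log(m_{ij}/p_{ij})$. Moreover $\sum\phi(p_e)\le\phi(p_{ij})$, because $\phi$ is convex and $\phi(0)=0$. Now apply Theorem \ref{t Gurvits}.

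\section{The volume as a determinant.}\label{S volume}

In this section we attach to a Heegaard diagram a matrix of determinant $\exp(\vol/6\pi)$. The matrix is carried by a graph with at most $N(\h)$ perfect matchings. We treat closed manifolds in $\S$\ref{ss closed} and links in $\S$\ref{ss links}.

\subsection{Closed manifolds.}\label{ss closed}

Let $Y$ be closed, oriented, and irreducible, with infinite fundamental group $\Gamma$. Then $Y$ is aspherical. Hence $\Gamma$ is torsion-free, and it is not a free group.

Let $\h$ be a genus $g$ diagram for $Y$, with handlebodies $U_\alpha$ and $U_\beta$. Let $a_i\in\Gamma$ be represented by the core loop of $U_\alpha$ dual to the disk bounded by $\alpha_i$. Define $b_j\in\Gamma$ in the same way using $U_\beta$. Only the conjugacy classes of these elements matter. The diagram gives a handle decomposition of $Y$, and the chain complex of the universal cover takes the form
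$$C:\qquad 0\to\Z\Gamma\xrightarrow{\ \del_3\ }\Z\Gamma^g\xrightarrow{\ A\ }\Z\Gamma^g\xrightarrow{\ \del_1\ }\Z\Gamma\to0.$$
Up to multiplication on either side by elements of $\pm\Gamma$, the entries of $\del_1$ are $a_i-1$ and those of $\del_3$ are $b_j-1$. Each point of $\beta_j\cap\alpha_i$ contributes one element of $\pm\Gamma$ to $A_{ji}$. Thus $A$ is carried by $G(\h)$.

The matrix $A$ is singular, so we must pass to a minor. To control the matchings of the minor, we need to delete a pair of curves that meet.

\begin{lem}\label{l pair}
There exist $i$ and $j$ such that $a_i\ne1$, $b_j\ne1$, and $\alpha_i\cap\beta_j\ne\emptyset$.
\end{lem}

\begin{proof}
Let $I=\{i:a_i\ne1\}$ and $J=\{j:b_j\ne1\}$. Suppose that every $\alpha_i$, $i\in I$, misses every $\beta_j$, $j\in J$. The disks bounded by these curves then have disjoint product neighborhoods in their handlebodies.

Form $X_1$ from $U_\alpha$ by removing the neighborhoods of the $\alpha$ disks indexed by $I$ and adding those of the $\beta$ disks indexed by $J$. Let $X_2$ be the closure of its complement. Then $X_1$ is a connected handlebody with $2$-handles attached, and the image of $\pi_1(X_1)$ in $\Gamma$ is generated by conjugates of the $a_i$, $i\notin I$. This image is trivial. By symmetry, $X_2$ is connected and $\pi_1(X_2)$ has trivial image.

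Consider the graph with two vertices and one edge for each component of $X_1\cap X_2$. By van Kampen's theorem, its fundamental group is the quotient of $\Gamma$ by the normal closure of these two images. Hence $\Gamma$ is free, a contradiction.
\end{proof}

\begin{prop}\label{p closed}
There is a bipartite graph $G'$ with $P(G')\le N(\h)$ that carries a matrix $A'$ over $\Z\Gamma$ with $\log\Delta(A')=\vol(Y)/6\pi$.
\end{prop}

\begin{proof}
Choose $i$ and $j$ as in Lemma \ref{l pair}. Delete the vertices corresponding to $\alpha_i$ and $\beta_j$ from $G(\h)$ to obtain $G'$, and delete the corresponding column and row from $A$ to obtain $A'$. Adding a fixed point of $\alpha_i\cap\beta_j$ turns each perfect matching of $G'$ into one of $G(\h)$. Therefore $P(G')\le N(\h)$.

Let $C'\subset C$ be spanned by the $0$-cell and the $i$-th $1$-cell. Let $C''\subset C$ be spanned by all cells except the $3$-cell and the $j$-th $2$-cell. Both are subcomplexes. The complexes $C'$, $C''/C'$, and $C/C''$ each have two terms, and their differentials are $a_i-1$, $A'$, and $b_j-1$, up to trivial units.

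Since $a_i$ and $b_j$ have infinite order, (D2) and (T1) show that $C'$ and $C/C''$ are det-$L^2$-acyclic with zero torsion. Theorem \ref{t LS} and two applications of (T2) show that $C''/C'$ is det-$L^2$-acyclic with torsion $-\vol(Y)/6\pi$. It lies in degrees $2$ and $1$, so (T1) completes the proof.
\end{proof}

\subsection{Links.}\label{ss links}

Let $L$ be a link in a closed, oriented $3$-manifold. Suppose that its exterior $X$ is irreducible and has incompressible boundary. This holds for every non-split link in $S^3$ other than the unknot. Put $\Gamma=\pi_1(X)$.

\begin{prop}\label{p links}
For any Heegaard diagram $\h$ of $L$, the graph $G(\h)$ carries a matrix $A$ over $\Z\Gamma$ with $\log\Delta(A)=\vol(X)/6\pi$.
\end{prop}

\begin{proof}
Removing disks around the basepoints of $\h$ gives a sutured diagram for $X$ with meridional sutures. It builds $X$ from $R\times[0,1]$, where $R\subset\del X$ is a union of meridional annuli. There is a $1$-handle with belt circle $\alpha_i$ for each $i$, and a $2$-handle along $\beta_j$ for each $j$. The chain complex of the universal cover, relative to the preimage of $R$, therefore has two terms. Its differential $A$ is carried by $G(\h)$.

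Each component of $R$ collapses to a meridian, which has infinite order in $\Gamma$. By (D2) and (T1), the chain complex of the preimage of $R$ is det-$L^2$-acyclic with zero torsion. Now apply Theorem \ref{t LS}, (T2), and (T1).
\end{proof}

\section{Determinants and perfect matchings.}\label{S estimate}

Our goal in this section is a bound on the determinant of a matrix in terms of the graph that carries it. We state the result and outline its proof in $\S$\ref{ss overview}, and supply the details in $\S\S$\ref{ss feedback}--\ref{ss count}.

\subsection{Overview of the estimate.}\label{ss overview}

Set
$$\kappa=1+\frac1{1-\log2}=4.258\ldots$$

\begin{thm}\label{t estimate}
Let $\Gamma$ be any group, and let $A$ be a matrix over $\Z\Gamma$ carried by a bipartite graph $G$. Then
$$\Delta(A)\le P(G)^\kappa.$$
\end{thm}

For the trivial group, the theorem holds with exponent $1$ by expanding the determinant. In general there is no such expansion. The bound (D3) is no substitute, even after rescaling the columns. For example, if $G$ is a cycle of length $2n$, then $P(G)=2$, while the best bound obtained in this way is $2^n$. Stabilizations and handleslides introduce long chains of this kind into Heegaard diagrams. The point of the theorem is that its exponent does not depend on $n$.

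We first dispose of the case $P(G)=0$. By Hall's theorem, there are $k$ rows of $A$ whose non-zero entries lie in $k-1$ columns. Multiply these columns by $t$ and these rows by $1/t$, and let $t\to0$. The entries stay bounded while the determinant is divided by $t$, so (D3) forces $\Delta(A)=0$. From now on we assume that $P(G)\ge1$.

A perfect matching $x$ determines a directed graph $D$. Number the vertices of $G$ so that $x$ joins $r_v$ to $c_v$ for each $v$. Then $D$ has vertices $1,\dots,n$, and an arc $v\to u$ for each edge between $r_v$ and $c_u$ that is not in $x$. Loops and parallel arcs are allowed. Taking the symmetric difference with $x$ identifies the perfect matchings of $G$ with the families of vertex-disjoint directed cycles in $D$.

Given $s\in\R^n$, define
$$\lambda_v(s)=\max\Big\{1,\ \sum_{v\to u}e^{s_u-s_v}\Big\},$$
where the sum runs over the arcs leaving $v$. The proof of Theorem \ref{t estimate} has three steps. First, we choose $x$ so that a set $F$ of vertices meets every directed cycle of $D$, and
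\begin{equation}\label{e F}
2^{|F|}\le P(G).
\end{equation}
Second, we prove that every $s$ satisfies
\begin{equation}\label{e scale}
\Delta(A)\le2^{|F|}\prod_v\lambda_v(s).
\end{equation}
Third, we identify the best choice of $s$ with a circulation of maximal entropy in $D$, and use this circulation to produce many matchings. The result is
\begin{equation}\label{e lambda}
\inf_s\ \prod_v\lambda_v(s)\le P(G)^{1/(1-\log2)}.
\end{equation}
These three inequalities together give the theorem.

\subsection{A small set meeting every cycle.}\label{ss feedback}

The first step is a standard halving argument.

\begin{lem}\label{l feedback}
There exist a perfect matching $x$ and a set $F$ of vertices of the associated graph $D$ such that $D-F$ has no directed cycle and (\ref{e F}) holds.
\end{lem}

\begin{proof}
If $P(G)\ge2$, then two perfect matchings differ at some vertex. Hence some edge at that vertex lies in at least one, and at most half, of the perfect matchings. Record this edge, delete its two ends, and repeat. After at most $\log_2P(G)$ steps, the remaining graph has exactly one perfect matching. Let $x$ consist of this matching and the recorded edges, and let $F$ index the recorded edges. A directed cycle in $D-F$, including a loop, would give a second perfect matching of the remaining graph.
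\end{proof}

We fix $x$ and $F$ for the rest of the section.

\subsection{Rescaling and elimination.}\label{ss scale}

Fix $s$, and abbreviate $\lambda_v=\lambda_v(s)$. Give each arc $a:v\to u$ the weight
$$\sigma_a=e^{s_u-s_v}/\lambda_v.$$
The weights leaving any vertex sum to at most $1$. They are thus the transition probabilities of a random walk on $D$, which is allowed to die. A \emph{return path} is a directed path of positive length that starts and ends in $F$ and has no other vertex in $F$. Distinct return paths from a vertex $v\in F$ are disjoint events for the walk. Consequently,
\begin{equation}\label{e return}
\sum_{\text{return paths }\gamma\text{ from }v}\ \prod_{a\in\gamma}\sigma_a\le1.
\end{equation}

\begin{lem}\label{l scale}
Inequality (\ref{e scale}) holds.
\end{lem}

\begin{proof}
Multiply each row of $A$ by the inverse of the label on its edge in $x$. This does not change $\Delta(A)$. It puts the matrix in the form $I+B$, where $B_{vu}$ is a sum of elements of $\pm\Gamma$, one for each arc $v\to u$. Let $E$ and $\Lambda$ be the diagonal matrices with entries $e^{s_v}$ and $\lambda_v$, and put $B'=\Lambda^{-1}E^{-1}BE$. By (D1) and (D2),
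$$\Delta(A)=\Delta(I+E^{-1}BE)=\Delta(\Lambda^{-1}+B')\prod_v\lambda_v.$$

The diagonal entries of $\Lambda^{-1}$ lie in the closed unit disk. Apply (D4) and the maximum principle to these entries, one at a time. We obtain a diagonal matrix $Z$, with complex entries of modulus $1$, such that
$$\Delta(\Lambda^{-1}+B')\le\Delta(Z+B')=\Delta(I-S),\qquad S=-Z^{-1}B'.$$
By construction,
\begin{equation}\label{e S}
\|S_{vu}\|_1\le\sum_{a:v\to u}\sigma_a.
\end{equation}
It remains to show that $\Delta(I-S)\le2^{|F|}$.

Write $S$ in block form with respect to $F$ and its complement $K$. Since $D-F$ has no directed cycle, $S_{KK}$ is strictly triangular in a suitable ordering of $K$. Thus $I-S_{KK}$ has determinant $1$, and its inverse is the finite sum $W=\sum_{k\ge0}S_{KK}^k$. Setting $T=S_{FF}+S_{FK}WS_{KF}$, we have
$$I-S=\begin{pmatrix}I&-S_{FK}W\\0&I\end{pmatrix}
\begin{pmatrix}I-T&0\\0&I-S_{KK}\end{pmatrix}
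\begin{pmatrix}I&0\\-WS_{KF}&I\end{pmatrix}.$$
Hence $\Delta(I-S)=\Delta(I-T)$.

The entry $T_{vu}$ is a sum over the return paths from $v$ to $u$. By (\ref{e return}) and (\ref{e S}), $\sum_u\|T_{vu}\|_1\le1$ for each $v\in F$. The norms of the entries in each row of $I-T$ therefore sum to at most $2$, and (D3) gives $\Delta(I-T)\le2^{|F|}$.
\end{proof}

\subsection{The entropy of a circulation.}\label{ss entropy}

Let $\mathcal K$ be the set of non-negative weightings $f=(f_a)$ of the arcs of $D$ for which the total weight $f_v$ leaving each vertex $v$ is at most $1$. This set is compact and convex. An element of $\mathcal K$ is a \emph{circulation} if the total weight entering each vertex $v$ also equals $f_v$.

For a probability vector $q$, write $H(q)=-\sum q_a\log q_a$. When $f_v>0$, let $q^v$ be the probability vector $(f_a/f_v)$ on the arcs leaving $v$. Define
$$h(f)=\sum_{v:\,f_v>0}f_vH(q^v).$$
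This function is continuous and concave on $\mathcal K$. The next lemma is a form of the duality familiar from matrix scaling.

\begin{lem}\label{l dual}
We have $\inf_s\sum_v\log\lambda_v(s)=\max h(f)$, where the maximum is over all circulations in $\mathcal K$.
\end{lem}

\begin{proof}
For real numbers $t_a$, the maximum of $\sum q_at_a+H(q)$ over probability vectors $q$ equals $\log\sum e^{t_a}$. Also $\max\{0,t\}=\max_{0\le c\le1}ct$. Applying both facts at each vertex gives
$$\sum_v\log\lambda_v(s)=\max_{f\in\mathcal K}\Phi(f,s),\qquad
\Phi(f,s)=h(f)+\sum_{a:v\to u}f_a(s_u-s_v).$$
The function $\Phi$ is continuous, concave in $f$, and affine in $s$. Since $\mathcal K$ is compact, the minimax theorem \cite{Sion} lets us exchange the infimum over $s$ with the maximum over $f$. Finally, $\inf_s\Phi(f,s)$ equals $h(f)$ if $f$ is a circulation, and $-\infty$ otherwise.
\end{proof}

\subsection{From circulations to matchings.}\label{ss count}

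\begin{lem}\label{l count}
Every circulation $f\in\mathcal K$ satisfies $(1-\log2)\,h(f)\le\log P(G)$.
\end{lem}

\begin{proof}
Give weight $f_a/2$ to the edge of $G$ corresponding to an arc $a$, and weight $1-f_v/2$ to the edge of $x$ between $r_v$ and $c_v$. Since $f$ is a circulation, this is a fractional matching. We apply (\ref{e Bethe}) and group its terms according to the vertex $r_v$.

A vertex with $f_v=0$ contributes zero. Otherwise, put $t=f_v/2\le1/2$ and $q=q^v$. The edge in $x$ contributes $-\phi(t)+t\log t$. The other edges at $r_v$ contribute $-t\log t+tH(q)+\sum_a\phi(tq_a)$. Since
$$\phi(u)=-u+\sum_{k\ge2}\frac{u^k}{k(k-1)},$$
the total contribution of $r_v$ is
$$tH(q)+\sum_a\phi(tq_a)-\phi(t)=tH(q)-\sum_{k\ge2}\frac{t^k}{k(k-1)}\Big(1-\sum_aq_a^k\Big).$$
The inequality $1-y\le-\log y$ gives
$$1-\sum_aq_a^k=\sum_aq_a(1-q_a^{k-1})\le(k-1)H(q).$$
The contribution is therefore at least
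$$H(q)\Big(t-\sum_{k\ge2}\frac{t^k}k\Big)=H(q)\big(2t+\log(1-t)\big).$$
The function $2t+\log(1-t)$ is concave, vanishes at $t=0$, and equals $1-\log2$ at $t=1/2$. Hence it is at least $(1-\log2)f_v$. Summing over $v$ proves the lemma.
\end{proof}

We halved the circulation because (\ref{e Bethe}) can give nothing at full capacity. For example, its right-hand side vanishes when every $p_e$ is $0$ or $1/2$.

Lemmas \ref{l dual} and \ref{l count} give (\ref{e lambda}). This completes the proof of Theorem \ref{t estimate}.

\section{The size of a Heegaard Floer complex.}\label{S size}

\subsection{The lower bound.}\label{ss lower}

\begin{thm}\label{t main}
Let $\h$ be any Heegaard diagram of a closed, oriented, irreducible $3$-manifold $Y$. Then
$$\vol(Y)\le26\pi\log N(\h).$$
Likewise, let $\h$ be any Heegaard diagram of a link whose exterior $X$ is irreducible and has incompressible boundary. Then $\vol(X)\le26\pi\log N(\h)$.
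\end{thm}

\begin{proof}
If $\pi_1(Y)$ is finite, then $\vol(Y)=0$ and $N(\h)\ge|H_1(Y)|\ge1$. Otherwise, Proposition \ref{p closed} and Theorem \ref{t estimate} give
$$\exp\big(\vol(Y)/6\pi\big)=\Delta(A')\le P(G')^\kappa\le N(\h)^\kappa.$$
Since $6\kappa<26$, the first assertion follows. For a link, use Proposition \ref{p links} in place of Proposition \ref{p closed}.
\end{proof}

No admissibility hypothesis is needed. The theorem applies equally to grid diagrams and other diagrams with extra basepoints on the link.

\subsection{The converse.}\label{ss converse}

The upper bound comes from a triangulation. We use a theorem of J\o rgensen and Thurston (see \cite{KR}): for each $\epsilon>0$ there is a constant $K(\epsilon)$ such that every closed hyperbolic $3$-manifold $Y$ of injectivity radius at least $\epsilon$ has a triangulation with at most $K(\epsilon)\vol(Y)$ tetrahedra.

\begin{thm}\label{t converse}
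For each $\epsilon>0$ there is a constant $C(\epsilon)$ such that every closed, oriented hyperbolic $3$-manifold $Y$ of injectivity radius at least $\epsilon$ satisfies
$$\frac{\vol(Y)}{26\pi}\le\log M(Y)\le C(\epsilon)\vol(Y).$$
Moreover, every closed, oriented hyperbolic $3$-manifold $Y$ satisfies
$$\frac{\vol(Y)}{26\pi}\le\inf_{Y'\to Y}\frac{\log M(Y')}{\deg(Y'\to Y)}\le C(1)\vol(Y),$$
where the infimum is over all connected finite covers.
\end{thm}

\begin{proof}
The lower bounds follow from Theorem \ref{t main}, since volume is multiplicative under covers.

Suppose that $Y$ has a triangulation with $t$ tetrahedra. The boundary of a regular neighborhood of the $1$-skeleton is a Heegaard surface of genus $t+1$. We may choose the $\alpha$ curves from among its intersections with the triangles, and the $\beta$ curves from among the meridians of the edges. Each $\alpha$ curve then contains at most three intersection points. Hence $M(Y)\le3^{t+1}\le9^t$, and we may take $C(\epsilon)=K(\epsilon)\log9$.

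Finally, $\pi_1(Y)$ is residually finite, so $Y$ has a finite cover of injectivity radius at least $1$. Applying the first upper bound to this cover gives the second.
\end{proof}

The first upper bound needs some hypothesis on the injectivity radius. Indeed, Dehn fillings of a fixed hyperbolic knot exterior have bounded volume, while $M(Y)\ge|H_1(Y)|$ is unbounded among them.

\subsection{Finite covers.}\label{ss covers}

The argument of $\S$\ref{S estimate} also bounds the matchings in a covering graph.

\begin{lem}\label{l lift}
If $\widetilde G\to G$ is a $d$-fold covering of bipartite graphs, then $P(\widetilde G)\le P(G)^{\kappa d}$.
\end{lem}

\begin{proof}
If $G$ violates Hall's condition, then so does $\widetilde G$. We may therefore assume that $P(G)\ge1$. Pull back $x$, $D$, $F$, a vector $s$, and the weights $\sigma_a$ to the cover. Every directed cycle of $\widetilde D$ meets $\widetilde F$, and (\ref{e return}) holds in $\widetilde D$.

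Let $\mathcal C$ be a family of vertex-disjoint directed cycles in $\widetilde D$. The product of $e^{s_u-s_v}$ over its arcs equals $1$. Since each $\lambda_v\ge1$, we obtain
$$1\le\prod_{a\in\mathcal C}\sigma_a\cdot\prod_{v\in D}\lambda_v(s)^d.$$
The family $\mathcal C$ is determined by the subset of $\widetilde F$ that it meets, together with one return path from each vertex in that subset. By (\ref{e return}), the sum of $\prod_{a\in\mathcal C}\sigma_a$ over all families is at most $2^{d|F|}$. Hence
$$P(\widetilde G)\le\Big(2^{|F|}\prod_{v\in D}\lambda_v(s)\Big)^d.$$
Now apply (\ref{e F}) and (\ref{e lambda}).
\end{proof}

\begin{thm}\label{t covers}
Let $\h$ be a weakly admissible pointed Heegaard diagram for a closed, oriented $3$-manifold $Y$. Every connected $d$-fold cover $Y'\to Y$ satisfies
$$\rk\widehat{HF}(Y')\le N(\h)^{\kappa d}.$$
\end{thm}

\begin{proof}
The preimage of $\h$ is a Heegaard diagram $\h'$ for $Y'$ with $d$ basepoints, and $G(\h')$ is a $d$-fold cover of $G(\h)$. A non-zero, non-negative periodic domain in $\h'$ that avoids the basepoints would push forward to one in $\h$. Thus $\h'$ is weakly admissible. By \cite[\S4]{OSlink}, its chain complex has homology of rank $2^{d-1}\rk\widehat{HF}(Y')$. This complex has $P(G(\h'))$ generators, so Lemma \ref{l lift} applies.
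\end{proof}

\subsection{Spanning tree models and strong L-spaces.}\label{ss applications}

We return to the models discussed in the introduction. Let $D_K$ be a diagram of a knot $K$ with $c$ crossings, and let $\tau$ be its number of Kauffman states. These states correspond to the spanning trees of a graph with $c$ edges, so $\tau\le2^c$. Theorem \ref{t main} immediately gives the following result.

\begin{cor}\label{c optimal}
Let $\nu>0$. If $\vol(S^3-K)\ge\nu c$, then every Heegaard diagram of $K$ has at least $\tau^{\nu/(26\pi\log2)}$ generators. If $\Sigma(K)$ is irreducible and $\vol(\Sigma(K))\ge\nu c$, then the same is true of every Heegaard diagram of $\Sigma(K)$.
\end{cor}

In these cases, no choice of diagram improves on the models of \cite{OSalt} and \cite{Greene} by more than a fixed power. For example, suppose that $D_K$ is prime and twist-reduced, with $t\ge2$ twist regions, each containing between $7$ and $r$ crossings. Futer, Kalfagianni, and Purcell proved that $\vol(S^3-K)>0.70735\,(t-1)$ \cite[Theorem 1.2]{FKP}. The first part of the corollary thus applies with $\nu=0.35/r$, whatever the signs of the twists.

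Following Levine and Lewallen \cite{LL}, a rational homology sphere is a \emph{strong L-space} if it has a diagram with $N(\h)=|H_1(Y)|$. Such a diagram is weakly admissible, since it has no periodic domains. Theorems \ref{t main} and \ref{t covers} specialize as follows.

\begin{cor}\label{c strong}
An irreducible strong L-space $Y$ satisfies $\vol(Y)\le26\pi\log|H_1(Y)|$. Every connected $d$-fold cover $Y'$ of a strong L-space $Y$ satisfies $\rk\widehat{HF}(Y')\le|H_1(Y)|^{\kappa d}$.
\end{cor}

Greene's diagram shows that the branched double-cover of a non-split alternating link is a strong L-space. Greene and Levine asked whether there are any others \cite{GL}. If there are none, then a volume bound of this form follows from Stoimenow's theorem. Corollary \ref{c strong} confirms this prediction without answering their question.

\section{Speculation.}\label{S speculation}

We have not tried to optimize the constant in Theorem \ref{t main}. It cannot be lowered below $2\pi$ for links, since there are alternating links for which the ratio of the volume to $\log\det$ tends to $2\pi$ \cite{CKP}. Part of our loss is combinatorial, and it is tempting to guess that this part can be removed.

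\begin{conj}\label{conj exponent}
Every matrix $A$ over a group ring that is carried by a bipartite graph $G$ satisfies $\Delta(A)\le P(G)$.
\end{conj}

This would replace $26\pi$ by $6\pi$. The corresponding sharpening of Lemma \ref{l lift} was conjectured by Vontobel \cite{Vontobel}. Conjecture \ref{conj exponent} holds for $1\times1$ matrices by (D3). A reduced genus one diagram of a $(1,1)$-knot has vanishing differential, so Proposition \ref{p links} already gives $\vol(S^3-K)\le6\pi\log\rk\widehat{HFK}(K)$ for these knots. Reaching $2\pi$ for all diagrams of links would prove the Vol-Det conjecture, and it would require a different idea.

In another direction, one would like to remove the hypothesis on the injectivity radius from Theorem \ref{t converse}. A twist region with $k$ crossings contributes about $\log k$ to the logarithm of the number of Kauffman states. It also typically produces a short geodesic in the branched double-cover, whose length is a negative power of $k$. This suggests that closed hyperbolic manifolds satisfy
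$$\log M(Y)\asymp\vol(Y)+\sum_\gamma\log\frac1{\ell(\gamma)},$$
where the sum runs over the primitive closed geodesics shorter than a fixed small constant. The $L^2$-torsion does not see the second term, so our method does not reach it.

\end{document}
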